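\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{const}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb Q}\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fj}{\mathfrak j}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\wt}{\widetilde}\newcommand{\hO}{\widehat\Omega}\newcommand{\bO}{\overline\Omega}
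\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Bs}{Bs}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}\DeclareMathOperator{\lc}{lc}

\begin{document}

\title[Transcendental cohomology of Calabi--Yau varieties]{Boundedness of the transcendental cohomology of Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the cohomology modulo coniveau one of a projective variety with canonical singularities and trivial canonical class in terms of its dimension alone. The bound is unconditional for varieties that are not fibered in varieties of Kodaira dimension zero, such as Calabi--Yau manifolds of Picard number one. In general it uses the existence of good minimal models. It follows that the lc-trivial fibrations of given relative dimension and index involve only finitely many period domains, and that the associated Baily--Borel compactifications have bounded dimension and a Hodge bundle of bounded Cartier index. The proof uses Frobenius push-forwards in place of fractional powers of a polarization.
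\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Transcendental cohomology}
Let $X$ be a complex projective variety of dimension $n$ and $\wt X$ a resolution. Let $N^1\subset H^*(\wt X,\bQ)$ be the space of classes that vanish on some dense Zariski open set. The number
\[b_\tr(X):=\dim H^*(\wt X,\bQ)/N^1\]
is a birational invariant. We call $X$ \emph{Calabi--Yau} if it has canonical singularities and $K_X\sim0$. In that case the smallest rational Hodge substructure $T(X)\subset H^n(\wt X,\bQ)$ containing the volume form is simple, so $\dim T(X)\le b_\tr(X)$.

It is not known whether Calabi--Yau manifolds of a given dimension have finitely many topological types. We prove the corresponding finiteness for transcendental cohomology. The general case uses the following statement.
\begin{itemize}
\item[(GM)] Every projective klt pair $(Y,\Delta)$ with $\kappa(K_Y+\Delta)\ge0$ has a good minimal model.
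\end{itemize}
A proof has recently been announced by OpenAI \cite{OAIa}; see also \cite{Xu}. We keep (GM) as an explicit hypothesis wherever it is needed.

\begin{thm}\label{thm:main}
Assume \emph{(GM)}. For each $n$ there is a constant $C(n)$ such that $b_\tr(X)\le C(n)$ for every Calabi--Yau variety $X$ of dimension $n$, and for every smooth projective $n$-fold $X$ of Kodaira dimension zero.
\end{thm}

We say that $X$ is \emph{primitive} if it has no rational fibration $X\dashrightarrow Z$, with $0<\dim Z<n$, whose general fiber has Kodaira dimension zero. For these varieties no hypothesis is needed.

\begin{thm}\label{thm:primitive}
Primitive Calabi--Yau varieties of dimension $n$ have bounded $b_\tr$. This applies to all $\bQ$-factorial terminal Calabi--Yau varieties of Picard number one.
\end{thm}

Both theorems come from one unconditional estimate. The \emph{width} $w(A)$ of a divisor $A$ is the supremum of the multiplicities, at a very general point, of the effective $\bQ$-divisors that are $\bQ$-linearly equivalent to $A$.

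\begin{thm}\label{thm:balanced}
Let $X$ be a Calabi--Yau $n$-fold with a big $\bQ$-Cartier divisor $A$ such that $w(A)^n\le\beta\vol(A)$. Then $b_\tr(X)$ is bounded in terms of $n$ and $\beta$.
\end{thm}

The hypothesis is unchanged when $A$ is rescaled. It puts no bound on the degree of an integral polarization.

\subsubsection{Past work}
Calabi--Yau varieties with an ample Weil divisor of bounded volume form a bounded family by Birkar \cite{Bir}. Without a polarization, the boundedness theorems known to us require more structure: an elliptic fibration \cite{Gro,FHS}, a fibration in abelian or symplectic varieties \cite{EFGMS}, or, for pairs, rational connectedness \cite{Xu}. They do not cover Calabi--Yau manifolds of Picard number one. Fujino and Mori \cite{FM} showed that the middle Betti number of the fiber controls the denominators in the canonical bundle formula. Uniform bounds for these denominators, and for the index of $K_X$, have been announced in \cite{OAIb,OAIc}. Such statements bound roots of unity acting on the volume form. Theorem \ref{thm:main} bounds the Hodge structure on which they act. For instance, if $X'$ is the index one cover of a klt variety with torsion canonical class of order $d$, then $T(X')$ is a vector space over $\bQ(\zeta_d)$, so $\varphi(d)\le C(n)$.

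\subsection{Period domains of lc-trivial fibrations}
Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT} proved that the moduli part $\mathbf M$ of an lc-trivial fibration is b-semiample. It is the Hodge bundle of a variation of Hodge structures $V^\tr$, the transcendental part of the middle cohomology of a cyclic cover of the fibers. For a universal family, the ample model of $\mathbf M$ is their Baily--Borel compactification of the moduli space. In \cite[\S7.2.4]{BFMT} they discuss the effective b-semiampleness conjecture, and ask for uniform statements among variations with a common period domain. We show that finitely many period domains suffice.

\begin{thm}\label{thm:fibration}
Assume \emph{(GM)}. For all $n,d$ there is an integer $c>0$ with the following property. Let $(Y,\Delta)\to Z$ be an lc-trivial fibration of projective varieties whose general fiber $(F,\Delta_F)$ is a klt pair of dimension $n$ with $d(K_F+\Delta_F)\sim0$. Then:
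\begin{enumerate}
\item $\rk V^\tr\le c$, so only finitely many period domains occur;
\item the ample model $Q$ of $\mathbf M$ has dimension at most $c$;
\item $c\mathbf M$ is $\bQ$-linearly equivalent to the pullback of an ample Cartier divisor on $Q$.
\end{enumerate}
\end{thm}

Part (3) is a necessary condition for effective b-semiampleness. We do not prove that conjecture, and we do not bound $N^1$.

\subsection{Proof outline}
Rescale $A$ so that its width and volume are both about $1$. If $A$ were very ample, every class would be represented by a form with poles on a divisor of bounded degree. But $A$ may have a huge denominator, and there may be no such divisor.
\begin{enumerate}
\item Using the diagonal of $X\times X$ and Kawamata's semipositivity theorem, we trivialize the jet bundles of $X$ on an alteration, up to an error controlled by a $\bQ$-divisor $D$ that is equivalent to a bounded multiple of $A$.
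\item In characteristic $p\gg0$, the Frobenius push-forward of $\cO(\ell A)$, with $\ell$ comparable to $p$, behaves like $p^n$ copies of a line bundle of class about $A$. A Koszul complex built from it shows that the coherent cohomology of $X$, up to a space of bounded dimension, dies when we allow poles along a bounded multiple of $D$.
\item Applying this to the de Rham complex gives Theorem \ref{thm:balanced}.
\item If the width of $A$ is much larger than $\vol(A)^{1/n}$, then $X$ is fibered, and $A$ dominates the canonical class of the fibration. That class is integral, and \cite{BFMT} helps to bound its width from below. Adding up such classes produces a divisor to which Theorem \ref{thm:balanced} applies.
\end{enumerate}
The use of Frobenius in (2) is suggested by the lim Ulrich sequences of \cite{IMW}. The fibration in (4) is constructed as in \cite{EKL,Nak,HK}.

\subsection{Paper outline}
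Section \ref{sec:prelim} collects facts about widths. Sections \ref{sec:jets}, \ref{sec:frob} and \ref{sec:dR} carry out steps (1), (2) and (3). Theorems \ref{thm:main} and \ref{thm:primitive} are proved in \S\ref{sec:balanced}, and Theorem \ref{thm:fibration} in \S\ref{sec:pairs}.

\subsection*{Notation}
\begin{itemize}
\item A point is \emph{very general} if it is generic over a countable algebraically closed field of definition of the data.
\item The \emph{rank} of a morphism of sheaves or complexes on a projective variety means the largest of the ranks of the maps it induces on hypercohomology groups.
\item On a Calabi--Yau variety, $\varpi$ is a generator of $\omega_X$. We write $\Omega^{[j]}$ for the reflexive $j$-forms, and $\bO^j\subset\Omega^{[j]}$ for the image of the K\"ahler forms. The ideal $\fj$ is defined by $\bO^n=\fj\varpi$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

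\subsection{Widths and successive minima}
The width is homogeneous and superadditive on $\bQ$-effective divisors, and it does not decrease under dominant pullback. We have $\vol(L)\le w(L)^n$, and $w(L)\ge1$ if $h^0(L)\ge2$. On big divisors $w$ depends only on the numerical class, and it extends continuously to the big cone. For pseudoeffective $L$ and ample $H$, put $\bar w(L)=\lim_{\eta\to0^+}w(L+\eta H)$. This function is concave, and $\bar w\ge w$ on $\bQ$-effective divisors.

Let $A$ be an ample $\bQ$-divisor on a projective $n$-fold, and $x$ a very general point. Let $\Bs_x(t)$ be the intersection of all effective $G\sim_\bQ A$ with $\mult_xG>t$. The successive minima of Ambro and Ito \cite{AI} are
\[\epsilon_j=\epsilon_j(A)=\inf\{t:\Bs_x(t)\text{ has codimension}<j\text{ at }x\}.\]
Here $\epsilon_1=w(A)\ge\dots\ge\epsilon_n$, the last minimum is the Seshadri constant at $x$, and
\begin{equation}\label{eq:AI}
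\epsilon_1\cdots\epsilon_n\le A^n\le n!\,\epsilon_1\cdots\epsilon_n .
\end{equation}
We also use the differentiation lemma \cite{EKL,Nak,AI}. If $F\ni x$ is a component of $\Bs_x(t)$, then every effective $G\sim_\bQ A$ satisfies
\begin{equation}\label{eq:diff}
\mult_FG\ge\mult_xG-t.
\end{equation}

\begin{lem}\label{lem:gap}
Let $X$ be Calabi--Yau and $A$ ample with $w(A)\le1$. Suppose that $\epsilon_i\ge\delta$ and $\epsilon_{i+1}<\delta/4$ for some $1\le i<n$. Then there is a rational fibration $X\dashrightarrow Z$ with $\dim Z=i$ whose very general fiber $F$ satisfies:
\begin{enumerate}
\item $(\delta/2)^i\,A^{n-i}\cdot F\le A^n$;
\item $w(A|_F)\le n!\,(2/\delta)^i\epsilon_{i+1}$;
\item $w(K_{\wt F})\le(2n/\delta)\,w(A|_F)$ for a resolution $\wt F$.
\end{enumerate}
\end{lem}

\begin{proof}
Both $\Bs_x(\delta/4)$ and $\Bs_x(3\delta/4)$ have codimension $i$ at $x$, so they have a common component $F\ni x$ of that codimension. By \eqref{eq:diff}, the divisors that cut out $\Bs_x(3\delta/4)$ have multiplicity $>\delta/2$ along $F$. For very general $y\in F$ this gives $\Bs_y(\delta/4)\subset\Bs_x(3\delta/4)$, and therefore $\Bs_y(\delta/4)=F$ near $y$. So the component $F$ is unique, and it is the same for $x$ and $y$. The rational map $x\mapsto F$ to the Chow variety is the required fibration.

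Part (1) is B\'ezout's inequality for $i$ general members of the linear system spanned by these divisors. Restricting divisors to $F$ gives $\epsilon_j(A|_F)\ge\epsilon_{i+j}$. Hence \eqref{eq:AI} and (1) yield
\[w(A|_F)\,\epsilon_{i+2}\cdots\epsilon_n\le A^{n-i}\cdot F\le n!\,(2/\delta)^i\epsilon_{i+1}\cdots\epsilon_n,\]
which is (2). The same linear system gives an effective $\Delta\sim_\bQ\lambda A$, with $\lambda\le2n/\delta$, that has $F$ as an lc center. By adjunction \cite[Theorem 1.1]{FH}, on the normalization of $F$ the class $\lambda A-K_F$ is an effective divisor plus the trace of a b-nef one. So $(\lambda+\eta)A-K_F$ is $\bQ$-effective for rational $\eta>0$, and (3) follows.
\end{proof}

\subsection{Ranks of morphisms of complexes}

\begin{lem}\label{lem:rank}
Let $K_0\to\dots\to K_{n+1}$ be morphisms of complexes of sheaves concentrated in degrees $0,\dots,n$. If every $K_t^j\to K_{t+1}^j$ has rank at most $r$, then $K_0\to K_{n+1}$ has rank at most $(n+1)r$. For $\cO$-linear complexes, the same holds with every term replaced by its derived tensor product with a fixed complex.
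\end{lem}

\begin{proof}
The classes in $\bH^i(K_0)$ that die in $\bH^i(K_1^0)$ form a subspace of codimension at most $r$. Their images in $\bH^i(K_1)$ come from the subcomplex $K_1^{\ge1}$. Conclude by induction on the number of terms.
\end{proof}

\section{Jets on Calabi--Yau varieties}\label{sec:jets}

To prove Theorem \ref{thm:balanced} we may pass to the ample model of $A$ \cite{BCHM}, which is again Calabi--Yau. By \eqref{eq:AI} we have $w(A)\le n!\beta\epsilon_n$. After rescaling $A$ we are in the following situation, which we keep until the end of \S\ref{sec:dR}.

\begin{setup}
$X$ is Calabi--Yau of dimension $n\ge2$, and $A$ is a fixed ample $\bQ$-divisor with $\epsilon_n>1$, $w(A)\le V$ and $A^n\le V$. A number is \emph{bounded} if it is bounded in terms of $n$ and $V$. The letters $C$ and $N$ denote bounded positive integers that may grow from line to line.
\end{setup}

A \emph{model} is a generically finite surjection $\pi\colon Y\to X$ from a smooth projective variety such that $A_Y=\pi^*A$ is integral and $\hO=\pi^*\Omega^1_X/\text{torsion}$ is locally free. Then $\det\hO=\fj\cO_Y=:\cO_Y(-J)$. The degree of $\pi$ is not required to be bounded, and we freely pull data back to higher models.

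An effective $\bQ$-divisor $\Theta$ on a model is \emph{small} if $cA_Y-\Theta$ is $\bQ$-effective for a bounded integer $c$. After extracting roots, we then have $\Theta\le\dv s$ for some $s\in H^0(cA_Y)$ on a higher model.

\subsection{Positivity of K\"ahler differentials}

\begin{lem}\label{lem:diagonal}
There are a bounded integer $t$, integers $k/2\le m\le k$, and a section $u\in H^0(tkA)\otimes H^0(kA)$ on $X\times X$ with the following properties. It vanishes to order $m$ along the diagonal, and its leading form $u_m$ at a general point makes $(\bP^{n-1},\frac{n+1}m\dv u_m)$ klt.
\end{lem}

\begin{proof}
Let $\Gamma$ be the intersection of $n-1$ general members of $|k_0A|$, with $k_0\gg0$. By Miyaoka's theorem \cite{Miy}, $\Omega^1_X|_\Gamma$ is nef. It has degree zero, so its symmetric powers are semistable of degree zero. Let $\mathcal S\subset(\Sym^m\Omega^1_X)^{\vee\vee}$ have rank $r$. Take leading terms successively along the flag of complete intersections that ends in $\Gamma$. This gives
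\begin{equation}\label{eq:h0}
h^0(\mathcal S(kA))\le r\!\!\sum_{b\in\mathbb N^{n-1},\,|b|\le k/k_0}\!\!\big((k-|b|k_0)A\cdot\Gamma+1\big)=r\,\frac{k^nA^n}{n!}(1+o(1)),
\end{equation}
uniformly in $m$ and $\mathcal S$.

Let $k$ be large and divisible. Filter $H^0(tkA)\otimes H^0(kA)$ by the order $m$ along the diagonal, and let $r_m$ be the rank of the sheaf generated by the leading forms of degree $m$. By \eqref{eq:h0},
\[\textstyle\sum_m r_m\ge\big((1+1/t)^{-n}-o(1)\big)h^0(kA).\]
Let $R_m\ge r_m$ be the dimension of the space of degree $m$ leading forms of $H^0(kA)$ at a general point. Then $\sum R_m=h^0(kA)$. Since $\epsilon_n>1$, all forms of degree $m\le k$ occur. So for some $m\in[k/2,k]$, our leading forms span a system on $\bP^{n-1}$ of codimension
\[R_m-r_m\le\frac{3V}t\frac{k^{n-1}}{(n-1)!}.\]
A base point of multiplicity $\mu$ imposes at least $\mu^{n-1}/(n-1)!$ conditions. If $t>3V(2n+2)^{n-1}$, all base points therefore have multiplicity less than $m/(n+1)$. A general $u$ of order $m$ then works.
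\end{proof}

\begin{prop}\label{prop:sandwich}
On some model there are bounded integers $0<a\le b$, a subsheaf $\Omega^-\cong\cO_Y(-aA_Y)^{\oplus n}$ of $\hO$, and $0\ne s_1\in H^0(bA_Y)$, such that $s_1$ kills $\hO/\Omega^-$ and $J\le\dv s_1$.
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{We find a locally free $\cN\subset\hO$ of rank $n$ such that $\cN(a_0A_Y)$ is nef, where $a_0=(n+1)(t+1)k/m$.}

Take a model on which $\frac kmA_Y$ is integral. Let $G$ be the pullback of $\frac{n+1}m\dv u$ to $Y\times X$, and let $I$ be the ideal of the graph of $\pi$. Choose a log resolution $\mu\colon T\to Y\times X$ of $G$ and $I$. Let $E\subset T$ be the divisor obtained by blowing up the generic point of the graph, with projection $g\colon E\to Y$. The divisor $M=K_{T/Y\times X}-\lfloor\mu^*G\rfloor$ has coefficient $-2$ along $E$, and $R^1\mu_*\cO(M)=0$ by local vanishing. Therefore
\[\cN:=g_*\cO_E(M+E)=\mu_*\cO(M+E)/\mu_*\cO(M)\subset I/I^{(2)}=\hO.\]
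The general fiber of $\cN$ is $H^0(\bP^{n-1},\cO(1)\otimes\cJ(\frac{n+1}m\dv u_m))$, which has dimension $n$.

Since $K_X\sim0$, we have $\cN(a_0A_Y)=g_*(\omega_{E/Y}\otimes L)$ with $L^m\cong\cO_E(m\{\mu^*G\})$. This is a direct summand of the direct image of the relative canonical sheaf of a resolved cyclic cover. Birationally that cover extracts an $m$th root of $u_m^{n+1}$, so it is pulled back from a fixed family over an open subset of $X$. Choose $Y$ so that this family is smooth away from an snc divisor and has unipotent local monodromy. Then the direct image is locally free and nef \cite{Kaw,Kol}.

\textbf{Step 2.} \emph{We embed $\cN$ in a split bundle.}

Write $\det\cN=\cO(-D_0)$. Then $D_0\ge J$, and $D_0$ is small because $na_0A_Y-D_0$ is nef. On $\bP(\cN)$ the class $\xi=\cO(1)+a_0A_Y$ is nef. Let $H$ be ample on $Y$ and $\eta>0$ small. Let $Y_1$ be the intersection of $n-1$ general members of a large multiple of $\xi+\eta H$. Then
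\[\frac{\xi\cdot A_Y^{n-1}\cdot Y_1}{A_Y^n\cdot Y_1}=\frac{(na_0A_Y-D_0+(n-1)\eta H)\cdot A_Y^{n-1}}{A_Y^n}\le na_0+1 .\]
By Siu's criterion \cite[Theorem 2.2.15]{Laz}, $b_0A_Y-\xi$ is big on $Y_1$ for an integer $b_0>n(na_0+1)$. So on a cover of $Y_1$ the tautological quotient of $\cN$ maps nontrivially to $\cO(b_0A_Y)$. The variety $Y_1$ is irreducible, and its general fiber over $Y$ spans $\bP^{n-1}$. Thus, on a higher model, $n$ Galois conjugates of this map give an injection $\cN\subset\mathcal B=\cO(b_0A_Y)^{\oplus n}$. Its determinant vanishes on a divisor $D_1\sim nb_0A_Y+D_0$, which is small.

Take $s_0\in H^0(cA_Y)$ with $c>b_0$ bounded and $\dv s_0\ge D_0+D_1$. Put $\Omega^-=\mathcal B(-\dv s_0)$ and $s_1=s_0^2$.
\end{proof}

\subsection{Dilated jets}
This subsection applies both over $\bC$ and after reduction modulo a large prime $p$. Let $y\in Y$. A general linear projection gives an affine neighborhood $\operatorname{Spec}R$ of $\pi(y)$ and a finite map $z\colon\operatorname{Spec}R\to\mathbb A^n$ such that $dz_1,\dots,dz_n$ is a basis of $\hO$ at $y$. We call $z$ \emph{adapted} to $y$. Write $dz_1\wedge\dots\wedge dz_n=\delta\varpi$. Near $y$ the function $\delta$ defines $J$, so it divides $s_1$.

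\begin{lem}\label{lem:local}
\begin{enumerate}
\item $\delta\,\Omega^{[j]}\subset\bigoplus_IR\,dz_I$, and $\fj\,\Omega^{[j]}\subset\bO^j$.
\item $\partial^\alpha f\in\delta^{1-2|\alpha|}R$ for $f\in R$ and $|\alpha|\ge1$.
\item In characteristic $p$, we have $\delta^pR\subset\bigoplus_{0\le\alpha_i<p}R^pz^\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\eta=\sum\eta_Idz_I$ is reflexive, then $\eta\wedge dz_{I^c}=\pm\delta\eta_I\varpi$ is regular. This holds for any $n$ functions with independent differentials, which proves (1). In particular $\delta\partial_i$ preserves $R$, and (2) follows by induction.

Part (3) is a standard argument with the different, cf.\ \cite{LS,HH}. The ring $R$ is Cohen--Macaulay, so it has a basis $e_i$ over the polynomial ring. Since $\omega_R=R\varpi$, the dual basis for the trace form is $e_i^*/\delta$ with $e_i^*\in R$. The $p$th powers of these two bases are again dual bases of the function field. Hence $\delta^pf=\sum e_i^p\operatorname{Tr}(e_i^{*p}f)$.
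\end{proof}

\begin{const}\label{const:A}
Put $\zeta_i=1\otimes z_i-z_i\otimes1$. Let $\sum_jg_{ij}dz_j$ generate the $i$th summand of $\Omega^-$ near $y$, and set
\[\xi_i=s_1^{-5}\sum\nolimits_jg_{ij}\zeta_j .\]
Let $\cA=\cO_Y[[\xi]]$ in characteristic zero, and $\cA=\cO_Y[\xi]/(\xi_1^p,\dots,\xi_n^p)$ in characteristic $p$. The matrix $s_1g^{-1}$ is regular, so $\zeta_j\in s_1^4\sum\cO_Y\xi_i$. Taylor's formula and Lemma \ref{lem:local}(2) give, for $f\in R$,
\[1\otimes f\equiv f+\sum\nolimits_j\partial_jf\,\zeta_j\pmod{s_1^5(\xi)^2\cA}.\]
So $\cA$ contains $1\otimes R$. Moreover, other adapted coordinates change $\xi_i$ only by an element of $(\xi)^2\cA$. Thus the algebras $\cA$ glue over $Y$. The graded lexicographic order on monomials defines a global filtration of $\cA$, and the monomial $\xi^\alpha$ spans a graded piece isomorphic to $\cO(|\alpha|(5b-a)A_Y)$.

For a line bundle $L$ on $X$, put $\cA_L=\cA\otimes_{1\otimes\cO_X}L$.
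\end{const}

\subsection{Sections with many leading terms}
Let $k$ be divisible. A nonzero $u\in H^0(Y,kA_Y)\otimes H^0(X,kA)$ has an expansion in $\xi$. Let $\ini(u)\in\mathbb N^n$ be its least exponent, so that $|\ini(u)|\le Vk$. The leading coefficient $\lc(u)$ is a section of $(2k+|\ini(u)|(5b-a))A_Y$.

\begin{lem}\label{lem:simplex}
For some $k$ there are such sections $u_0,\dots,u_n$ for which the vectors $\ini(u_i)-\ini(u_0)$ span a sublattice of $\mathbb Z^n$ of finite index $\Lambda\ge k^n/C$.
\end{lem}

\begin{proof}
For $k\gg0$ each space of leading coefficients has dimension at most $C\,h^0(kA_Y)$. So at least $k^n/C$ exponents occur. They lie in $[0,Vk]^n$, hence not in a hyperplane. Choose $n+1$ of them that span a simplex of largest volume, with vertices $\alpha_i$. Every exponent lies in $\alpha_0+\sum[-1,1](\alpha_i-\alpha_0)$, and this set contains at most $3^n\Lambda$ lattice points.
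\end{proof}

Fix these $k$ and $u_i$. Since $A$ is ample, for some $k'$ there are $v_1,\dots,v_\Lambda\in H^0(k'A_Y)\otimes H^0(k'A)$ whose exponents represent all cosets of the sublattice. For sufficiently small rational $\eta>0$, the divisor
\[\Theta=\dv s_1+\tfrac1k\sum\dv\lc(u_i)+\eta\sum\dv\lc(v_l)\]
is small. Enlarge it so that $\Theta\sim_\bQ cA_Y$ with $c$ a bounded integer. From now on all models are Galois over $X$. Add to $\Theta$ the average of its Galois conjugates. On a higher model the result is $\dv s$ for some $s\in H^0(2cA_Y)$. The average of the conjugates of $\dv s$ is the pullback of an effective divisor $D\sim_\bQ2cA$ on $X$. By construction,
\begin{equation}\label{eq:D}
\Theta\le\dv s,\qquad J\le\pi^*D\le2\dv s .
\end{equation}
We may assume that $\pi^*D$ is integral.

An ideal $\fa\subset\cO_X$ is \emph{controlled} if $v(\fa)\le C\,v(D)$ for all divisorial valuations $v$. The ideal $\fj$ is controlled, and so are products of boundedly many controlled ideals. When a controlled ideal appears in a hypothesis, the bounds in the conclusion may depend on its constant.

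\section{The Frobenius argument}\label{sec:frob}

In this section we prove the following.

\begin{prop}\label{prop:frob}
Let $\rho\colon\wt X\to X$ be a log resolution of $D$, and $\cT$ a vector bundle on $\wt X$. Suppose that $R\rho_*(\omega_{\wt X}\otimes\cT^\vee)$ is a sheaf $\cF$, and that $\fc\,\bO^j\subset\cF\subset\Omega^{[j]}$ for a controlled ideal $\fc$. Then $\cT\to\cT(\lfloor t\rho^*D\rfloor)$ has bounded rank for some bounded integer $t$.
\end{prop}

We may assume that $Y$ dominates $\wt X$ and that $\fc\cO_Y$ is invertible. Put $d=\deg\pi$ and $\cV=R\rho_*\cT=R\mathcal Hom(\cF,\cO_X)$.

Spread out all the data, and pass to a general geometric fiber of characteristic $p$. The prime $p$ is large compared with everything chosen in characteristic zero, and bounded constants will not depend on it. We may assume that $H^i(Y,\omega_Y(mA_Y))=0$ for all $i,m\ge1$. Indeed this holds over $\bC$, and Grauert--Riemenschneider and Serre vanishing reduce it to finitely many conditions. Let $F$ denote the Frobenius.

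\subsection{Killing cohomology}

\begin{lem}\label{lem:kill}
There is a section $\tau$ of a Cartier multiple $\ell'A$, with $\ell'\le Np$ and $\dv\tau\le NpD$, that has the following property. Let $L=\cO_X(\ell A)$ be a line bundle with $1\le\ell\le Cp$. Put $E=F_*L$ and $E'=F_*(L(\ell'A))$. For $1\le l\le n+1$, the morphism
\[\cV\otimes^LE^{\otimes l}\to\cV\otimes^LE'^{\otimes l}\]
induced by $\tau$ has rank at most a bounded multiple of $p^{nl}$.
\end{lem}

\begin{proof}
It suffices to apply $\tau$ to the last factor. By the projection formula, we must bound the rank of multiplication by $\tau$ on
\[\cM_X=LF^*\cV\otimes^L(F^*E)^{\otimes(l-1)}\otimes L .\]
Let $\cM=L\pi^*\cM_X$.

\textbf{Step 1.} \emph{We compare $\cM$ with an extension of line bundles.}

Take coordinates adapted to $y\in Y$, and $f\in\fc$ generating $\fc\cO_{Y,y}$. With $\Phi=\bigoplus R\,dz_I$, Lemma \ref{lem:local} gives
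\[f\Phi\subset\cF\subset\delta^{-1}\Phi,\qquad\delta E\subset\textstyle\bigoplus_\alpha R\,z^\alpha\subset E.\]
So near $y$ there are maps in both directions between $\cM$ and a free module in degree zero, and both composites are $(f\delta^l)^p$. This function divides $s^{Np}$ by \eqref{eq:D}. Hence $s^{Np}$ kills $\mathcal H^i(\cM)$ for $i\ne0$, and it kills the torsion of $\mathcal H^0(\cM)$.

After trivializing $L$, the free module is $F^*(\wedge^j\hO)^\vee\otimes(\cO_Y[\zeta]/(\zeta_i^p))^{\otimes(l-1)}$. By Proposition \ref{prop:sandwich} and Construction \ref{const:A}, it agrees up to a factor $s^{Np}$ with the globally defined bundle
\[\cW=F^*(\wedge^j\Omega^-)^\vee\otimes\cA_L^{\otimes(l-1)}\otimes\pi^*L .\]
That is,
\[\cW(-Np\dv s)\subset\mathcal H^0(\cM)/\text{torsion}\subset\cW(Np\dv s).\]
Here $N$ does not depend on $L$. The bundle $\cW$ has rank at most $2^np^{n(l-1)}$, and is an iterated extension of line bundles $\cO(mA_Y)$ with $m\ge1$ and $m/p$ bounded.

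\textbf{Step 2.} \emph{We construct $\tau$.}

Let $S=\bigoplus_{m\ge0}H^0(mA_Y)$. In the $S$-module $\bigoplus_{m\ge0}\bH^*(Y,\omega_Y\otimes\cM(mA_Y))$, let $M_0$ be the submodule of classes that vanish at the generic point. It contains all classes of nonzero cohomological degree. The bundles $\omega_Y\otimes\cW(mA_Y)$ have no higher cohomology for $m\ge0$. The hypercohomology spectral sequence has at most $n+1$ terms in each total degree. So Step 1 shows that $s^{Np}M_0=0$, for a larger $N$. Since $\cM$ comes from $X$, the same holds for every Galois conjugate of $s$.

Let $I\subset S$ be generated by the conjugates of $s^N$, so that $I^{[p]}M_0=0$. The ideal $I$ is generated in a single degree and $\dim S=n+1$. It therefore has a reduction $I_0$ with $n+1$ generators, say $I^{m+e}\subset I_0^m$ for all $m$. We choose $I_0$ and $e$ in characteristic zero. Then $I^{(n+1)p+e}\subset I^{[p]}$. The norm $\nu$ of $s$ has divisor $dD$ on $X$, and $\nu^N\in I^d$. Put $\tau=\nu^M$, where $M$ is the least multiple of the Cartier index of $A$ with $M\ge(n+2)Np/d$. For $p\gg0$ we have $\tau\in I^{(n+2)p-d}\subset I^{[p]}$ and $\dv\tau\le(n+3)NpD$.

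\textbf{Step 3.} \emph{We descend to $X$.}

Since $X$ is canonical, forms pull back to $Y$. The composite $\cO_X=\omega_X\to R\pi_*\omega_Y\to\omega_X$ is multiplication by $d$. So $\tau$ kills every class in $\bH^*(X,\cM_X)$ that vanishes at the generic point. Its rank is thus at most the dimension $h$ of the image of $\bH^0(X,\cM_X)$ in the generic stalk.

Fix $d$ sections of some $\omega_Y(m_0A_Y)$ that are independent over the function field of $X$. Multiplying by them, we get
\[dh\le h^0\big(\omega_Y\otimes\cW(m_0A_Y+Np\dv s)\big).\]
As $A_Y^n\le dV$, the right side is at most a bounded multiple of $d\,p^n\rk\cW$.
\end{proof}

\subsection{A nearly split injection}
Let $q=\lfloor p/(2nVk)\rfloor$, with $k$ as in Lemma \ref{lem:simplex}. For $0\le i\le n+1$ put
\[L_i=\cO_X((nqk+k'+i\ell')A),\qquad E_i=F_*L_i,\qquad W=H^0(X,E_0).\]
The section $\tau$ gives maps $E_0\to\dots\to E_{n+1}$, and $p^n/C\le\dim W\le Cp^n$.

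\begin{lem}\label{lem:split}
There are a bounded $N_0$ and a map $W\otimes\cO_X\to E_0^{\oplus N_0}$ with the following property. Let $v$ be a divisorial valuation over $Y$. Then $W\otimes\cO_v$ injects into $(E_{n+1}^{\oplus N_0}\otimes\cO_v)/\text{torsion}$, and its saturation is contained in $W\otimes\cO_v(N\pi^*D)$.
\end{lem}

\begin{proof}
Pull back $W\otimes\cO_X\to E_{n+1}$ by Frobenius and by $\pi$, and compose with the natural map to $\cA_{L_{n+1}}$. This gives
\[\sigma\colon H^0(L_0)\otimes\cO_Y\to\cA_{L_{n+1}},\qquad f\mapsto1\otimes\tau^{n+1}f.\]
Consider the $\Lambda q^n$ products $v_l\,u_0^{nq-|e|}u_1^{e_1}\cdots u_n^{e_n}$ with $0\le e_i<q$. Locally on $Y$ they are sections of the source of $\sigma$. Their images have distinct least exponents, all of degree less than $p$. The leading coefficients divide $s^{Np}$, by \eqref{eq:D} and the definition of $\Theta$. Let $r=\lfloor\Lambda q^n/2\rfloor\ge p^n/C$. The resulting triangular matrix shows that $s^{2rNp}$ lies in the ideal of $2r\times2r$ minors of $\sigma$.

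Pass to a normal blowup of $Y$ on which all nonzero ideals of minors are invertible. On each of finitely many charts, $\sigma$ is diagonal with entries $f_1\mid f_2\mid\cdots$. Since $f_r^r$ divides $f_1\cdots f_{2r}$, the entry $f_r$ divides $s^{2Np}$. Let $\lambda\colon H^0(L_0)\otimes\cO\to\cO^r$ be the projection to the first $r$ coordinates. If $\lambda(\mathbf w)$ is nonzero modulo the maximal ideal of $v$, then $v(\sigma\mathbf w)\le2Np\,v(s)$.

Choose a bounded $N_0$ with $N_0r\ge\dim W+n$, and general endomorphisms $g_1,\dots,g_{N_0}$ of $H^0(L_0)$. For a point $y$ of a chart and $[\mathbf w]\in\bP^{\dim W-1}$, the equations $\lambda_y(g_i\mathbf w)=0$ impose $N_0r$ conditions on the $g_i$. This exceeds the dimension of the space of pairs $(y,[\mathbf w])$. So $(\lambda g_i)_i$ is injective on every fiber. Use $(g_i)_i$ to define $W\otimes\cO_X\to E_0^{\oplus N_0}$.

Let $e(v)$ be the largest order of vanishing of the image of a primitive element of $W\otimes\cO_v$. Frobenius pullback multiplies orders by $p$, so $e(v)\le2Nv(s)$ for every $v$. Our map is defined on $X$, so $e(v)$ does not change when $v$ is replaced by a Galois conjugate. Averaging gives $e(v)\le2Nv(D)$.
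\end{proof}

\subsection{Proof of Proposition \ref{prop:frob}}
A map of sheaves $\cU\to\cE$ has a Koszul complex
\[K(\cU,\cE)=\big[\Sym^n\cU\otimes\cE\to\Sym^{n-1}\cU\otimes\wedge^2\cE\to\dots\to\wedge^{n+1}\cE\big]\]
in degrees $0,\dots,n$, with an augmentation $\Sym^{n+1}\cU\to K(\cU,\cE)$. Suppose that $\cU$ is a subbundle of a vector bundle $\cE$ on an $n$-fold. As $p>n+1$, the cone of the augmentation is $\wedge^{n+1}(\cE/\cU)[-n]$. The connecting morphism lies in an $\operatorname{Ext}^{n+1}$ of vector bundles, which vanishes. So in this case the augmentation has a retraction in the derived category.

Put $K_i=K(W\otimes\cO_X,E_i^{\oplus N_0})$. Exterior powers are functorial summands of tensor powers. By Lemmas \ref{lem:kill} and \ref{lem:rank},
\begin{equation}\label{eq:K}
\cV\otimes^LK_0\to\cV\otimes^LK_{n+1}\quad\text{has rank at most }Cp^{n(n+1)}.
\end{equation}

Let $\psi\colon Z\to Y$ be a normal projective modification on which the pullback $\cE$ of $E_{n+1}^{\oplus N_0}$, modulo torsion, is locally free, and the saturation $\cU$ of $W\otimes\cO_Z$ in $\cE$ is a subbundle. By Lemma \ref{lem:split}, $\Sym^{n+1}\cU\subset\Sym^{n+1}W\otimes\cO_Z(tD)$ for a bounded integer $t$. The map $\cO_Y\to R\psi_*\cO_Z$ has a retraction, adjoint to $\psi^*\omega_Y\to\omega_Z\to\psi^!\omega_Y$. Using both retractions we obtain
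\begin{multline*}
\Sym^{n+1}W\otimes\cO_X\to K_0\to K_{n+1}\to R(\pi\psi)_*K(\cU,\cE)\\
\to\Sym^{n+1}W\otimes R\pi_*\cO_Y(tD),
\end{multline*}
and the composite is the natural map. Tensor with $\cV$, and compose with $\cV\otimes^LR\pi_*\cO_Y(tD)\to R\pi_*\cT_Y(tD)$, where $\cT_Y$ is the pullback of $\cT$. Since $\dim\Sym^{n+1}W\ge p^{n(n+1)}/C$, it follows from \eqref{eq:K} that
\[H^i(\wt X,\cT)\to H^i(Y,\cT_Y(tD))\]
has bounded rank for all $i$. As $t$ does not depend on $p$, the same holds over $\bC$.

Finally, $(\wt X,\{t\rho^*D\})$ is klt, so the pullback of $\{t\rho^*D\}$ to $Y$ is an integral divisor $\le K_{Y/\wt X}$. The trace map then shows that $H^i(\wt X,\cT(\lfloor t\rho^*D\rfloor))$ injects into $H^i(Y,\cT_Y(tD))$. \qed

\section{The de Rham complex}\label{sec:dR}

\begin{lem}\label{lem:multiplier}
For bounded $t$, the multiplier ideal $\cJ_t=\cJ(X,tD)$ is controlled.
\end{lem}

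\begin{proof}
Let $\rho\colon\wt X\to X$ be a log resolution of $D$ and $\cJ_t$, so that $\cJ_t\varpi=\rho_*\omega_{\wt X}(-\lfloor t\rho^*D\rfloor)$. It suffices to consider the finitely many prime divisors $v$ of $\wt X$ with $v(\cJ_t)>0$. Reduce modulo $p$, and take coordinates with $v(\delta)=v(\fj)$. Let $f$ be a local equation of a Cartier multiple $t'D$, where $tp\le t'\le tp+O(1)$. By Lemma \ref{lem:local}(3) we can write $\delta^pf=\sum\phi_\alpha(f)^pz^\alpha$ with $\phi_\alpha\in\operatorname{Hom}_R(F_*R,R)$. By duality, $\phi_\alpha(f)\varpi$ is the Cartier trace of $g_\alpha f\varpi$ for some $g_\alpha\in R$. Computing this trace on $\wt X$ gives $\phi_\alpha(f)\in\cJ_t$. So $p\,v(\cJ_t)\le p\,v(\fj)+t'v(D)$. Letting $p\to\infty$, we get $v(\cJ_t)\le(t+1)v(D)$.
\end{proof}

\begin{prop}\label{prop:ideals}
For every controlled ideal $\fa$ and every $j$, there is a controlled ideal $\fa'\subset\fa$ such that $\fa'\bO^j\to\fa\bO^j$ has bounded rank.
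\end{prop}

\begin{proof}
Let $\fb=\fa\fj$. Take a log resolution $\rho$ of $\fb$ and $D$ on which $\hO$ is locally free, and write $\fb\cO_{\wt X}=\cO(-B)$. Let $\cG=\wedge^j\hO$, so that $\det\cG=\cO(-eJ)$ with $e\le2^n$. For $m,t\ge0$ define
\[\cF(m,t)=\rho_*\big(\omega_{\wt X}\otimes\cG\otimes\det\cG\,(-mB-\lfloor t\rho^*D\rfloor)\big).\]
Dividing by $\varpi$, we regard this as a subsheaf of $\Omega^{[j]}$. It contains $\fj^e\fb^m\cJ_t\bO^j$.

The bundles $\cG$ and $\cO(-B)$ are $\rho$-generated. So the corresponding higher direct images vanish, by Kawamata--Viehweg vanishing on $\bP(\cG)$. Locally on $X$, the bundle $\cO(-B)$ is generated by $n$ elements of $\fb$. Their Koszul complex gives $\cF(n,0)=\fb\cF(n-1,0)$, as in the proof of Skoda's theorem \cite[\S9.6]{Laz}. By Lemma \ref{lem:local}(1), $\cF(n,0)\subset\fa\bO^j$.

Apply Proposition \ref{prop:frob} with $\cT^\vee=\cG\otimes\det\cG(-nB)$. By Serre duality, $\cF(n,t)\to\cF(n,0)$ has bounded rank for some bounded $t$. Take $\fa'=\fj^e\fb^n\cJ_t$, which is controlled by Lemma \ref{lem:multiplier}.
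\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
An ideal $\fa$ defines a subcomplex
\[\mathcal K(\fa)=\big[\fa^{n+1}\to\fa^n\bO^1\to\dots\to\fa\bO^n\big]\]
of $(\bO^\bullet,d)$. By Proposition \ref{prop:ideals} there are controlled ideals $\cO_X=\fa_0\supset\dots\supset\fa_{n+1}$ such that each $\mathcal K(\fa_{i+1})\to\mathcal K(\fa_i)$ has bounded rank term by term. By Lemma \ref{lem:rank}, the morphism $\mathcal K(\fa_{n+1})\to\bO^\bullet\to R\rho_*\Omega^\bullet_{\wt X}$ has bounded rank.

Let $U\subset X$ be a dense open set on which $\fa_{n+1}$ is trivial and $\rho$ is an isomorphism. The extension by zero of $\bC_U$ maps to the analytification of $\mathcal K(\fa_{n+1})$. By GAGA, $H^i_c(U,\bC)\to H^i(\wt X,\bC)$ has bounded rank. Its Poincar\'e dual is the restriction $H^{2n-i}(\wt X,\bC)\to H^{2n-i}(U,\bC)$, whose kernel lies in $N^1_\bC$.
\end{proof}

\section{Divisors of comparable width and volume}\label{sec:balanced}

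From now on, ``bounded'' means bounded in terms of $n$.

\subsection{Proof of Theorem \ref{thm:primitive}}\label{sec:primitive}
Fix constants $\frac12=\delta_1\gg\delta_2\gg\dots\gg\delta_n>0$, each sufficiently small in terms of $n$ and the previous one. Let $A$ be ample on a Calabi--Yau variety $X$, scaled so that $\frac12\le w(A)\le1$. By \eqref{eq:AI}, either $A^n\ge\delta_n^n$, or
\begin{equation}\label{eq:gap}
\epsilon_i\ge\delta_i\quad\text{and}\quad\epsilon_{i+1}<\delta_{i+1}\qquad\text{for some }1\le i<n.
\end{equation}
In the first case Theorem \ref{thm:balanced} applies. In the second case Lemma \ref{lem:gap} gives a fibration for which $w(K_{\wt F})$ is as small as we please. A bounded pluricanonical system of a variety of general type is birational \cite{HM}, so $F$ is not of general type. Since $p_g(\wt F)>0$, the relative Iitaka fibration shows that $X$ is not primitive.

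Suppose that $X$ is $\bQ$-factorial and terminal of Picard number one. Resolve a rational fibration by $\wt X\to Z$. The pullback of an ample divisor of $X$ is numerically proportional to the pullback of a divisor of $Z$ plus an effective exceptional divisor. As $K_{\wt X}$ is effective and contains every exceptional divisor, it is big on the general fiber. So $X$ is primitive. \qed

\subsection{The moduli part}

\begin{lem}\label{lem:moduli}
Let $(Y,\Delta)\to Z$ be an lc-trivial fibration of projective varieties whose general fiber is a klt pair. Suppose that $\rk V^\tr\le r$, and put $c=|\mathrm{GL}_r(\mathbb F_3)|$. Let $\wt Z$ be a smooth model on which the moduli part descends, with boundary part $B_{\wt Z}$ and moduli part $M_{\wt Z}$.
\begin{enumerate}
\item $cM_{\wt Z}$ is $\bQ$-linearly equivalent to the pullback of an ample Cartier divisor on its ample model $Q$. Hence $M_{\wt Z}\sim_\bQ0$ or $w(M_{\wt Z})\ge1/c$.
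\item If $Y$ is Calabi--Yau and $\Delta=0$, then $cB_{\wt Z}$ is integral.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z'\to\wt Z$ be a log smooth compactification of the Galois cover that trivializes $V^\tr_{\mathbb Z}/3$. Its degree divides $c$. On $Z'$ the monodromy of $V^\tr$ is neat, and the moduli part is represented by the Schmid extension of the Hodge bundle. This line bundle is semiample \cite[Theorem 1.5]{BFMT}. By neatness it descends to an ample line bundle on its ample model $Q'$ \cite[\S3.6 and \S5.3]{BFMT}. The finite map $Q'\to Q$ has degree dividing $c$, and taking the norm proves (1).

For (2), let $z=0$ define a prime divisor of $\wt Z$ at a general point, and let $t_0$ be the log canonical threshold over it. Dividing $\varpi$ by a local generator of $\omega_{\wt Z}$ gives a rational section $\theta$ of the Hodge bundle. The function $|z|^{-2t}\|\theta\|^2$ is locally integrable exactly when $t<t_0$. By Schmid's norm estimates on $Z'$, $\|\theta\|$ equals $|z|^{m/c}$ up to logarithmic factors, for some integer $m$. So $t_0=1+m/c$.
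\end{proof}

The rank of $V^\tr$ is the dimension of the transcendental part of a very general fiber. In the rest of this section we assume (GM), and Theorem \ref{thm:main} in dimension less than $n$. Lemma \ref{lem:moduli} then holds with bounded $c$ whenever the fibers are Calabi--Yau varieties of dimension less than $n$.

\begin{lem}\label{lem:iitaka}
Let $Y$ be smooth and projective, with $\dim Y\le n$ and $p_g(Y)>0$. Let $\Sigma$ be a reduced snc divisor with $\kappa(K_Y+\frac12\Sigma)>0$. Then $w(K_Y+\frac12\Sigma)\ge1/C$.
\end{lem}

\begin{proof}
Consider the Iitaka fibration of a good minimal model. The canonical divisor of its general fiber is effective, so this fiber is Calabi--Yau and misses the boundary. The canonical bundle formula gives a generalized klt pair on the base with $K_Z+B_Z+M_Z$ ample. The coefficients of $B_Z$ lie in a fixed DCC set \cite{HMX}. By Lemma \ref{lem:moduli}(1) we may take a bounded multiple of $\mathbf M$ to be b-Cartier. By \cite[Theorem 1.3]{BZ}, a bounded multiple of $K_Z+B_Z+M_Z$ defines a birational map, so it moves in a pencil.
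\end{proof}

\subsection{Divisors of large width}
Call $X$ \emph{split} if it is birational to a Calabi--Yau variety that has a quasi-\'etale cover which is an abelian variety or a product of two Calabi--Yau varieties of smaller dimension.

\begin{prop}\label{prop:P}
There is a bounded $c$ with the following property. Let $X$ be a $\bQ$-factorial terminal Calabi--Yau $n$-fold that is not split. Let $A$ be a big $\bQ$-divisor with $w(A)^n>c\vol(A)$. Then there is a $\bQ$-effective integral Weil divisor $P$ with $w(P)>1/c$ such that $A-\frac{w(A)}cP$ is pseudoeffective.
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{We construct a fibration.}

Scale $A$ as in \S\ref{sec:primitive}. If $c>\delta_n^{-n}$, then \eqref{eq:gap} holds on the ample model of $A$. Let $f\colon X\dashrightarrow Z$ be the fibration of Lemma \ref{lem:gap}. Let $F$ be its normalized very general fiber on the ample model, and put $w_F=w(A|_F)$. Both $w_F$ and $w(K_{\wt F})$ are as small as we please in terms of $\delta_i$. By Lemma \ref{lem:iitaka}, $\kappa(\wt F)=0$.

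Let $L$ be the transform on $X$ of a general very ample divisor of $Z$. Since $X$ is terminal, the canonical divisor of a resolution contains all exceptional divisors. So easy addition gives $\kappa(L)=\dim Z$. For small $\eta>0$, a good minimal model of $(X,\eta L)$ is a small modification of $X$. After passing to it, and changing $Z$ birationally, we may assume that $f$ is a morphism. Its general fiber is Calabi--Yau.

Let $\cN\subset\Omega^{[1]}$ be the saturated conormal sheaf of the fibers. Put $\mathcal Q=\Omega^{[1]}/\cN$ and $P=\det\mathcal Q=-\det\cN$.

\textbf{Step 2.} \emph{We show that $A-P/C$ is pseudoeffective.}

By \cite{BDPP} it suffices to test this on a movable curve class $\gamma$. By \cite{CP}, the sheaf $\Omega^{[1]}$ is $\gamma$-semistable of slope zero. Let $\cN_1,\dots,\cN_r$ be the Harder--Narasimhan factors of $\cN$, in order of decreasing slope. Then
\[\mu(\cN_j)\le0,\qquad\mu(\cN_r)\le-P\cdot\gamma/n,\qquad\mu_{\max}(\mathcal Q)\le P\cdot\gamma,\qquad P\cdot\gamma\ge0 .\]

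Let $k$ be large and divisible. Expand sections of $kA$ at a varying point, and filter the trivial sheaf $H^0(kA)\otimes\cO_X$ in three stages:
\begin{itemize}
\item by the order $m\le k$ of vanishing along the fiber;
\item by the multidegree $(m_1,\dots,m_r)$ of the leading term in $\Sym^m\cN$;
\item by the order $l$ of vanishing of its coefficient on the fiber.
\end{itemize}
The foliation by fibers is regular in codimension one, so the leading term maps are regular in codimension one. Each graded piece therefore embeds in the reflexive hull of
\[\textstyle\bigotimes_j\Sym^{m_j}\cN_j\otimes\Sym^l\mathcal Q\otimes\cO(kA).\]
At a very general point the coefficients are germs of sections in $H^0(F,kA)$, so $l\le w_Fk$. Semistability is preserved by tensor products \cite{GKP}. Hence the piece has slope at most
\[kA\cdot\gamma-(m_r/n-w_Fk)\,P\cdot\gamma .\]

The pieces of a given multidegree have total rank at most $h^0(F,kA)$ times the number of monomials of that multidegree. So the pieces with $m_r\le\eta k$ have total rank at most $(k+1)^{i-1}(\eta k+1)h^0(F,kA)$. By Lemma \ref{lem:gap}(1), this is at most $\frac12h^0(kA)$ for $\eta=(\delta_i/2)^i/(3\,n!)$. The degrees of all the pieces add up to zero. Therefore
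\[A\cdot\gamma\ge\Big(\frac\eta{2n}-w_F\Big)P\cdot\gamma\ge\frac\eta{4n}P\cdot\gamma .\]

\textbf{Step 3.} \emph{We bound the width of $P$ from below.}

Choose $\wt Z$ as in Lemma \ref{lem:moduli} such that $\tilde f\colon X\dashrightarrow\wt Z$ maps every vertical prime divisor $E$ onto a divisor. Let $m_E$ be the multiplicity of $E$ in the pullback of that divisor. Let $t_E\le1/m_E$ be the log canonical threshold over it. We have $\det\cN=\tilde f^*K_{\wt Z}+\sum(m_E-1)E$ and $K_{\wt Z}+B_{\wt Z}+M_{\wt Z}\sim_\bQ0$. So
\[P\sim_\bQ\tilde f^*M_{\wt Z}+R,\qquad R=\sum(1-m_Et_E)E\ge0 .\]
By Lemma \ref{lem:moduli}, $P$ is $\bQ$-effective and a bounded multiple of $R$ is integral.

If $M_{\wt Z}\not\sim_\bQ0$, then $w(P)\ge1/C$ by Lemma \ref{lem:moduli}(1). If $\kappa(R)>0$, apply Lemma \ref{lem:iitaka} on a log resolution, with $\Sigma$ the reduced preimage of $R$. This gives $w(R_{\mathrm{red}})\ge1/C$, and again $w(P)\ge1/C$.

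In the remaining case $P\sim_\bQ R$ and $\kappa(R)=0$. A good minimal model of $(X,\eta R)$, for small $\eta>0$, contracts $R$. It is a Calabi--Yau variety on which $\det\cN\equiv0$. By the decomposition theorem \cite{HP}, it has a quasi-\'etale cover that is a product of an abelian variety and of irreducible Calabi--Yau and symplectic varieties. The irreducible factors have stable tangent sheaves \cite{GGK}, so the cover is not a single such factor. Then $X$ is split, contrary to our assumption.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The invariant $b_\tr$ does not decrease under generically finite covers. By the K\"unneth formula it is submultiplicative on products. A variety of Kodaira dimension zero has a good minimal model, whose index one cover is Calabi--Yau. By induction on $n$, we may thus assume that $X$ is a $\bQ$-factorial terminal Calabi--Yau variety that is not split. By Theorem \ref{thm:balanced}, it suffices to find a big $\bQ$-divisor with bounded $w^n/\vol$. So we may assume that Proposition \ref{prop:P} applies to every big $\bQ$-divisor.

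A big integral Weil divisor on $X$ becomes nef on a Calabi--Yau model \cite{BCHM}. It therefore has volume at least $1/C$, by \cite[Corollary 1.4]{Bir}. It is enough to find such a divisor of bounded width.

Let $B$ be a $\bQ$-effective integral divisor with $\bar w(B)$ bounded and $\kappa(B)<n$. We will either finish, or replace $B$ by a divisor with bounded $\bar w$ and larger Iitaka dimension. Starting from $B=0$, this ends after at most $n$ steps.

Let $\mathcal L\subset N^1(X)_{\mathbb R}$ be the space of classes $h$ such that $mB\pm h$ are pseudoeffective for some $m$. The class $B$ is interior to the cone $\mathcal L^+$ of pseudoeffective classes in $\mathcal L$. By concavity, there is a linear form $\ell$ on $\mathcal L$ with $\ell\ge\bar w$ on $\mathcal L^+$ and $\ell(B)=\bar w(B)$. Perturb it so that it is positive on $\mathcal L^+\setminus\{0\}$, keeping $\ell\ge\bar w$ and $\ell(B)\le\bar w(B)+1$.

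Fix an ample $H$. Among the $h\in\mathcal L$ with $H-h$ pseudoeffective, choose one that maximizes $\ell(h)$, and put $A_0=H-h$. The classes $A_t=tA_0+B$ are big for $t>0$, since $A_0+mB$ is big for $m\gg0$. The maximality of $h$ gives
\begin{equation}\label{eq:max}
h'\in\mathcal L\text{ and }A_t-h'\text{ pseudoeffective}\ \Longrightarrow\ \ell(h')\le\ell(B).
\end{equation}
Put $w_0=2c^2(\bar w(B)+1)$, with $c$ as in Proposition \ref{prop:P}.

Suppose first that $w(A_t)<w_0$ for all $t>0$. If $A_0$ were not numerically equivalent to the negative part of its divisorial Zariski decomposition, then $h^0(\lfloor mA_0\rfloor+H')$ would be unbounded in $m$ for some ample $H'$, by a theorem of Nakayama \cite[Proposition 3.3.2]{BCHM}. Then $w(A_t)$ would be unbounded too. So $A_0$ is numerically equivalent to an effective $\mathbb R$-divisor $G$. Now $B+G_{\mathrm{red}}$ is big and integral of width at most $w_0$, and we are done.

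Otherwise $w(A_t)=w_0$ for some $t$, because $w(A_t)\to\bar w(B)$ as $t\to0$. Choose a big $\bQ$-divisor $A$ with $A_t-A$ big and $w(A)\ge w_0/2$. Proposition \ref{prop:P} gives $P$ such that $A_t-\frac{w_0}{2c}P$ is pseudoeffective. Hence $\bar w(B+P)\le w_0+2c$.

It remains to see that $\kappa(B+P)>\kappa(B)$. Choose $m$ such that the moving part $P_m$ of $|mP|$ has $w(P_m/m)>1/c$. If $\kappa(B+P)=\kappa(B)$, the map defined by $|P_m|$ factors through the Iitaka fibration of $B$, so $P_m\in\mathcal L^+$. Then \eqref{eq:max} gives $w_0/(2c^2)<\ell(B)$, contradicting the choice of $w_0$. \qed

\section{Lc-trivial fibrations}\label{sec:pairs}

Let $(X,\Delta)$ be a projective klt pair of dimension $n$, and let $d$ be the least positive integer with $d(K_X+\Delta)\sim0$. Write a generator of $\omega_X^{[d]}(d\Delta)$ as $\theta^d/\phi$, where $\theta$ is a rational $n$-form and $\phi$ is a rational function. Let $X'$ be a smooth projective model of the cyclic cover $u^d=\phi$. As the pair is klt, the form $\theta/u$ is holomorphic on $X'$. Let $T(X,\Delta)\subset H^n(X',\bQ)$ be the smallest rational Hodge substructure containing it.

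\begin{prop}\label{prop:pairs}
Assume \emph{(GM)}. Then $\dim T(X,\Delta)$ is bounded in terms of $n$ and $d$.
\end{prop}

\begin{proof}
Put $e=3d$. Let $\Phi\subset\bP^{e-1}$ be the Fermat Calabi--Yau hypersurface, with affine equation $x_0^e+\dots+x_{e-2}^e+1=0$. Let $Y$ be a smooth projective model of
\begin{equation}\label{eq:fermat}
\phi^3y^e+x_1^e+\dots+x_{e-2}^e+1=0
\end{equation}
over $X$. The substitution $x_0=uy$ defines a generically finite map $X'\times\Phi\dashrightarrow Y$. The form $(\theta/u)\wedge\varpi_\Phi$ descends to a holomorphic form $\varpi_Y$, namely the product of $\theta$ and the residue form of \eqref{eq:fermat}.

Every pluricanonical form on $Y$ is $\psi\varpi_Y^m$ with $\psi\in\bC(X)$, since the general fiber over $X$ is birational to $\Phi$. Given a prime divisor $E\subset X$, we may take $\theta$ to generate $\omega_X$ along $E$; this only rescales $y$. Then $\phi$ is regular along $E$, because $\Delta\ge0$. So \eqref{eq:fermat} is generically smooth over $E$, and $\varpi_Y$ does not vanish there. Hence $\psi$ has no pole along $E$, and $\psi$ is constant. Thus $\kappa(Y)=0$ and $p_g(Y)=1$, and Theorem \ref{thm:main} bounds $\dim T(Y)$.

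Pullback and contraction define a morphism of Hodge structures
\[T(Y)\otimes H^{e-2}(\Phi,\bQ)^\vee\to H^n(X',\bQ).\]
Its image contains $\theta/u$ after complexification, so it contains $T(X,\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibration}]
The fiber of $V^\tr$ at a very general point is $T(F,\Delta_F)$, so Proposition \ref{prop:pairs} bounds its rank. The weight and level are bounded too. There are thus finitely many possible Hodge numbers, which proves (1). The moduli part is torsion along the general fibers of the period map of $V^\tr$. So $\dim Q$ is at most the dimension of the period domain, which proves (2). Part (3) is Lemma \ref{lem:moduli}(1).
\end{proof}

\end{document}
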